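\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\renewcommand{\O}{\mathscr O}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
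\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\hk}{hyperk{\"a}hler }

\begin{document}
\title{Algebraicity and non-existence of Joyce structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Joyce structures are complex \hk structures which are expected to encode the Donaldson-Thomas invariants of CY$_3$ categories. We prove that a meromorphic Joyce structure whose curvature is not annihilated by a lattice vector determines a polarised variation of Hodge structure of weight one, and that its curvature is rational on the universal vector extensions of the corresponding abelian varieties. No growth condition is assumed. We deduce that the stability space of a quiver with potential can carry a non-flat invariant Joyce structure only if the quiver has finite mutation type, and that for the quintic threefold the curvature of an invariant Joyce structure involves only classes of rank zero.
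\end{abstract}

\maketitle

\section{Introduction}

Bridgeland \cite{RHDT2} proposed that the Donaldson-Thomas (DT) invariants of a CY$_3$ triangulated category define a Joyce structure on its space of stability conditions $M$. Bridgeland and Strachan \cite{BStr} identified such a structure with a complex \hk metric on the total space $X=\cT_M$ of the tangent bundle. All the coupled examples known to us come from quadratic differentials, and are algebraic objects attached to a family of abelian varieties, although the definition mentions neither. In this paper we prove that the abelian varieties and the algebraicity are forced. It then follows that for most quivers with potential, and for the quintic threefold, a Joyce structure of the expected kind does not exist.

Let $M$ be a connected complex manifold of dimension $n$ with a bundle of lattices $\cL\subset\cT_M$, locally spanned by co-ordinate vector fields $\partial/\partial z_i$, and a constant integral skew form $\eta^{pq}$ on $\cT_M^*$. Unless stated otherwise $\eta$ is non-degenerate. Let $\theta_i$ be the induced co-ordinates on the fibres of $\pi\colon X\to M$. Over a small open set $U\subset M$, a \emph{meromorphic Joyce structure} is given by the fibrewise Hessian of a function $W(z,\theta)$ such that
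\begin{itemize}
\item[(W1)] the derivatives $W_i=\partial W/\partial\theta_i$ are meromorphic on $\pi^{-1}(U)$;
\item[(W2)] up to a function of $z$ alone, Pleba\'nski's second heavenly equation holds:
\begin{equation}\label{heaven}
\frac{\partial^2W}{\partial\theta_i\partial z_j}-\frac{\partial^2W}{\partial\theta_j\partial z_i}=\sum_{p,q}\eta^{pq}\cdot\frac{\partial^2W}{\partial\theta_i\partial\theta_p}\cdot\frac{\partial^2W}{\partial\theta_j\partial\theta_q};
\end{equation}
\item[(W3)] the third $\theta$-derivatives of $W$ are invariant under translation by $2\pi i\,\cL$.
\end{itemize}
Condition (W1) is the convention of \cite[Section 2.2]{Tw}, and (W3) is the weaker of the two periodicity conditions compared in \cite[Section 3.2]{BStr}. One also asks that $W$ be odd and homogeneous, but we shall not need this.

The curvature of the \hk metric is the tensor $\partial_\theta^4W$ of fourth derivatives \cite[Section 2.2]{BStr}. We call the Joyce structure \emph{full} if there is no nonzero flat local section of $\cL$ whose contraction with this tensor vanishes identically. Our main result is

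\begin{theorem}\label{main}
A full meromorphic Joyce structure on $M$ determines a holomorphic Lagrangian sub-bundle $F\subset\cT_M$ and a flat integral skew form $E$ on $\cL$, such that $(\cL,F,E)$ is a polarised variation of Hodge structure of weight one. For generic $z\in M$:
\begin{itemize}
\item[(a)] the polar set of the functions $W_i$ in the fibre $\cT_{M,z}$ is the inverse image of an ample divisor of class $E$ on the abelian variety $A_z=\cT_{M,z}/(F_z+2\pi i\,\cL_z)$;
\item[(b)] the functions $W_i$ are polynomials of bounded degree on the translates of $F_z$.
\end{itemize}
\end{theorem}

The quotient $\cT_{M,z}/2\pi i\,\cL_z\cong(\bC^*)^n$ is the complex manifold underlying the universal vector extension of $A_z$. The theorem shows that the curvature is rational for this second algebraic structure.

DT invariants are preserved by autoequivalences, so a Joyce structure defined by them must be preserved too. A Hodge structure as in Theorem \ref{main} is then constrained by the Schwarz lemma. In our first application the Euler form $\eta$ is allowed to be degenerate. We call a Joyce structure \emph{flat} if $\partial_\theta^4W$ vanishes on the image of $\eta\colon\cT_M^*\to\cT_M$. For non-degenerate $\eta$ this means that the metric is flat.

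\begin{theorem}\label{quiver}
Let $\cC$ be the CY$_3$ category of a connected quiver $Q$ with a non-degenerate potential, and let $M\subset\Stab(\cC)$ be the component containing the stability conditions with the standard heart. Suppose that $M$ carries a meromorphic Joyce structure which is not flat, and which is invariant under the spherical twists in the vertex simples. Then no quiver mutation-equivalent to $Q$ has three or more arrows between two vertices. In particular $Q$ has finite mutation type.
\end{theorem}

By \cite{FST}, such a quiver comes from a triangulated surface or lies in one of eleven exceptional mutation classes. So apart from these classes, which we do not decide, the quivers related to quadratic differentials are the only ones for which the proposal of \cite{RHDT2} can hold. For example the Kronecker quivers with at least three arrows are excluded.

\begin{theorem}\label{cy}
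Let $Y$ be a smooth projective threefold with trivial canonical bundle, and let $M$ be a component of its space of numerical stability conditions which is preserved by $\Pic(Y)$. Suppose that $M$ contains a holomorphic family $\sigma_t$, defined for $\Im t\gg0$, with $\sigma_{t+1}=\sigma_t\otimes L$ for an ample line bundle $L$. This holds for every smooth quintic, with the component constructed in \cite{Li}.

Then no $\Pic(Y)$-invariant meromorphic Joyce structure on $M$ is full: its curvature is annihilated by the vector $\rk\in\Hom(K_{\rm num}(Y),\bZ)$. If moreover $\O_Y$ is spherical, and its twist preserves $M$ and the Joyce structure, then the metric is flat.
\end{theorem}

\begin{remark}
In the construction summarised in \cite[Appendix A]{BStr}, the DT invariant of a class $\gamma$ enters through the function $e^{\theta(\gamma)}$. Fullness says that the classes on which $W$ depends, modulo cubic polynomials, span a sublattice of finite index. Thus Theorem \ref{cy} says that an invariant Joyce structure for the quintic cannot involve the classes of ideal sheaves of curves.

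Our results do not concern formal solutions of \eqref{heaven}, solutions defined on only part of each fibre, or solutions whose derivatives $W_i$ are multi-valued. Regarding the last case, recall that the flat sections of the pencil of connections of \cite{RHDT2} have expansions $-z_q/\epsilon+\theta_q-\epsilon\sum_p\eta^{pq}W_p+O(\epsilon^2)$, up to functions of $z$ in the third term. So the $W_i$ are single-valued whenever these expansions are.
\end{remark}

The proof of Theorem \ref{main} occupies Sections \ref{two}--\ref{five}. Where $W$ is large, the right-hand side of \eqref{heaven} dominates. We use this to show that the polar divisor is ruled by affine spaces, and that $W$ has polynomial behaviour in a neighbourhood of each of them which narrows polynomially at infinity. Periodicity spreads this control to parallel affine spaces, and produces the Hodge structure. A quantitative version of the first step then rules out directions in which there are no poles. The applications are in Section \ref{six}.

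\subsection{Relations with previous work}

Formal solutions of \eqref{heaven} built from DT invariants go back to Joyce \cite{Joy}; see also \cite{AP,BSt}. Meromorphic Joyce structures have been constructed for the A$_2$ quiver \cite{A2}, for holomorphic quadratic differentials \cite{Quad}, and for various spaces of meromorphic differentials on the sphere \cite{BDM,DM,Moy}. The abelian variety there is the Prym variety of the spectral curve, and Theorem \ref{main} can be viewed as a converse to these constructions. Dunajski and Moy \cite{DM} studied Lagrangian foliations of $M$ adapted to the metric as an additional structure. The conclusion of Theorem \ref{quiver} agrees with the classification of complete $\mathcal N=2$ theories which Cecotti and Vafa obtained on physical grounds \cite{CV}.

We borrow several general ideas. Partial Legendre transforms are standard in \hk geometry \cite{HKLR}. Section \ref{three} is modelled on the pseudoconcavity arguments of Siegel and Andreotti \cite{And}, and the choice of a point in Section \ref{five} comes from Wiman-Valiron theory \cite{Hay}. Theorem \ref{cy} uses Borel's argument for the monodromy theorem \cite{Sch}. The autoequivalence used for Theorem \ref{quiver} is related to the pseudo-Anosov functor of the Kronecker quiver \cite{DHKK}. Large volume stability conditions on general projective varieties have recently been constructed in \cite{Che,LLL}, but we use only the case of the quintic.

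\subsection*{Notation and terminology}
We put $V=\bC^n$, $\Lambda=\bZ^n$ and $\bT=V/\Lambda$, and call $\bR^n/\Lambda\subset\bT$ the compact torus. Periodic means $\Lambda$-invariant. A complex subspace of $V$ is rational if it is spanned by vectors of $\Lambda$. For $\alpha\in V^*$ we write $\eta(\alpha)=\eta(\alpha,-)\in V$, and $\perp$ refers to the symplectic form on $V$ inverse to $\eta$. Generic means outside a meagre set. The letters $c$ and $C$ denote positive constants which may change from line to line.

\section{The heavenly equation near a pole}\label{two}

In this section we show that the polar divisor is ruled by affine spaces along which the solution is tame, in a sense defined below.

\subsection{The local setting}\label{setting}
Until Section \ref{end} we consider a full Joyce structure over a co-ordinate ball $U\subset M$. After rescaling $\theta$ and $W$ by constants the period lattice is $\Lambda$. Put $f=(W_1,\dots,W_n)$, a meromorphic map from $U\times V$ to $V^*$.

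By (W3) we have $f_i(\theta+\lambda)-f_i(\theta)=B_i(\lambda,\theta)+b_i(\lambda)$ for $\lambda\in\Lambda$, where $B_i$ is bilinear. It is symmetric because translations commute. Subtracting $\frac12B_i(\theta,\theta)$ and a linear function, we obtain
\[f=\psi+\Pi,\]
where $\psi$ is periodic and $\Pi$ is a polynomial in $\theta$ of degree at most two. By working away from a hypersurface in $U$ we may assume that the coefficients of $\Pi$, and the function of $z$ in (W2), are holomorphic, and that the reduced polar divisor $\cD\subset U\times\bT$ of $\psi$ has no component pulled back from $U$.

Fullness means that $\partial_\lambda\psi\neq0$ for all nonzero $\lambda\in\Lambda$. A periodic function which is constant along a real vector $e$ is invariant under the closure of $\bR e+\Lambda$. So for generic $z$
\begin{equation}\label{full}
\partial_e\psi(z,-)\neq0\quad\text{for all nonzero }e\in\bR^n.
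\end{equation}

We shall need the equations in arbitrary local co-ordinates $(s,z)$ on $U\times V$. Let subscripts $a,b$ denote derivatives along vector fields tangent to $V$. The symmetry of the Hessian says that
\begin{equation}\label{closed}
\<f_a,\theta_b\>=\<f_b,\theta_a\>.
\end{equation}
Using this, the pairing of $\theta_a$ with the $z_k$-derivative of $f$ at fixed $\theta$ equals $\alpha_{ka}=\<f_{z_k},\theta_a\>-\<f_a,\theta_{z_k}\>$, where now $s$ is held fixed. Contracting \eqref{heaven} with $\theta_a$ and $\theta_b$ therefore gives
\begin{equation}\label{param}
\eta(f_a,f_b)=\sum_k\big(\theta^k_b\,\alpha_{ka}-\theta^k_a\,\alpha_{kb}\big)+\varpi_z(\theta_a,\theta_b),
\end{equation}
where the skew form $\varpi_z$ depends only on $z$. The right-hand side is polynomial in the first derivatives, and at most linear in $f$.

\subsection{Tame functions}

\begin{defn}
Let $I\subset V$ be a complex subspace and $x\in V$. A meromorphic function $g$ on $V$ is \emph{tame along $x+I$} if for some $N\geq1$ the expression $g(x+\zeta^Nu+\zeta^{-1}v)$ extends to a meromorphic function of $(u,v,\zeta)\in V\times I\times\bC$.
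\end{defn}

By Levi's extension theorem \cite{Siu} it is enough that the function extends across one point of the hyperplane $\zeta=0$.

\begin{lemma}\label{normal}
Suppose that $g$ is tame along $I$, and write points of $V=I'\oplus I$ as $(u,v)$. Then $g=G_0/G_1$ for coprime entire functions such that, for some $d$, the pair $G=(G_0,G_1)$ satisfies
\[|G(u,v)|\leq CR^d\quad\text{for }R\geq1,\ |u|\leq R^{-N},\ |v|\leq R.\]
The Taylor series of $G$ contains only monomials $u^\alpha v^\beta$ with $|\beta|\leq N|\alpha|+d$. If $g$ is entire, its own Taylor series has this form.
\end{lemma}

\begin{proof}
Write $g(\zeta^Nu,v/\zeta)=P_0/P_1$ with $P_0,P_1$ coprime entire functions of $y=(u,v,\zeta)$. The quotient is invariant under the $\bC^*$-action $t\cdot y=(t^{-N}u,tv,t\zeta)$. Hence $P(t\cdot y)=t^de^{h(t,y)}P(y)$ for an integer $d$ and a holomorphic function $h$ with $h(1,y)=0$, and then $h(tt',y)=h(t,t'y)+h(t',y)$. If $h_0(y)$ is the mean of $h(t,y)$ over $|t|=1$, then $e^{h_0}P$ is homogeneous of weight $d$. So it equals $\zeta^dG(\zeta^Nu,v/\zeta)$, where $G$ is its restriction to $\zeta=1$. Both claims about $G$ follow because this expression is entire. If $g$ is entire then $g(\zeta^Nu,v/\zeta)$ has a pole of finite order along $\zeta=0$, which gives the last claim.
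\end{proof}

\subsection{The ruling of the polar divisor}
Call a point of $\cD$ \emph{good} if near it $\cD=\{\tau=0\}$ is smooth and submersive over $U$, the map $\tau^kf$ is holomorphic and nonzero for some $k\geq1$, and the Gauss maps of the hypersurfaces $\cD_z\subset\bT$ have constant rank. The other points lie in an analytic subset of $U\times\bT$ of codimension two. So for generic $z$ they form a proper analytic subset of each component of $\cD_z$.

\begin{prop}\label{key}
Let $x\in\cD_z$ be a good point, let $K_x\subset V$ be the kernel of the derivative of the Gauss map at $x$, and put $I_x=K_x^\perp$. Then $x+K_x\subset\cD_z$ and $I_x\subset K_x$, and the components of $f(z,-)$ and $\psi(z,-)$ are tame along $x+I_x$.
\end{prop}

\begin{proof}
\emph{Step 1: co-ordinates.} Since $f$ is a closed 1-form on each fibre, $\tau^kf$ is proportional to $d_\theta\tau$ on $\cD$. Thus $[f]$ restricts to the Gauss map. Let $r-1$ be its rank. After a general linear change of co-ordinates on $V$, the functions
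\[w=f_1^{-1/k},\qquad t=(f_2/f_1,\dots,f_r/f_1),\qquad y=(\theta_{r+1},\dots,\theta_n),\qquad z\]
are local co-ordinates, and $\cD=\{w=0\}$. Write
\[f=w^{-k}\phi,\qquad\phi=\sum_{m\geq0}w^m\phi_{(m)}(t,y,z),\qquad\theta=\sum_{m\geq0}w^m\theta_{(m)}(t,y,z).\]
The first $r$ components of $\phi$ are $(1,t)$, and $\phi_{(0)}$ is independent of $y$.

Put $s_1=-(w/k)\partial_w$ and $\delta_1=1+s_1$, and for $2\leq i\leq r$ put $s_i=\delta_i=\partial/\partial t_i$. Then $s_if=w^{-k}\delta_i\phi$. Writing $\partial_a=\partial/\partial y_a$, and $\phi^a$ for the corresponding component of $\phi$, equations \eqref{closed} and \eqref{param} give
\begin{gather}
\<\delta_i\phi,\partial_a\theta\>=\<\partial_a\phi,s_i\theta\>,\qquad\partial_a\phi^b=\partial_b\phi^a,\label{one}\\
\eta(\delta_i\phi,\partial_a\phi)=w^kP_{ia},\qquad\eta(\delta_i\phi,\delta_j\phi)=w^kP_{ij}.\label{evol}
\end{gather}
Here the $P$ are polynomials of degree at most three in $\phi$ and the derivatives of $\phi$ and $\theta$ along $s_i,\partial_a,\partial_z$, with coefficients holomorphic in $(w,z)$.

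Set $w=0$. By \eqref{one} the vectors $\partial_a\theta_{(0)}$ span the annihilator $K(t,z)$ of the $r$ covectors $\delta_i\phi_{(0)}$. So $\theta_{(0)}$ is affine in $y$, and the fibres of the Gauss map are open subsets of affine spaces parallel to $K(t,z)$. This gives $x+K_x\subset\cD_z$. The vectors $e_i(t,z)=\eta(\delta_i\phi_{(0)})$ span $K(t,z)^\perp$, and by \eqref{evol} they lie in $K(t,z)$. Let $\hat e_i$ denote their last $n-r$ components, viewed as vector fields in $y$.

\emph{Step 2: the coefficients are polynomials.} Let $\cP_d$ be the space of germs in $(t,y,z)$ annihilated by all products of $d+1$ of the commuting fields $\hat e_i$. Then $\cP_d\cP_{d'}\subset\cP_{d+d'}$, and $\partial_a$ preserves $\cP_d$. The derivatives in $t$ and $z$ map $\cP_d$ to $\cP_{d+1}$, since their commutators with $\hat e_i$ are fields in $y$ with coefficients independent of $y$. All derivatives of $\phi_{(0)}$ lie in $\cP_0$, and those of $\theta_{(0)}$ lie in $\cP_1$. We claim that
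\begin{equation}\label{deg}
\phi_{(m)}\in\cP_{6m-2},\qquad\theta_{(m)}\in\cP_{6m}\qquad(m\geq1).
\end{equation}
Assume this for smaller indices, and take the coefficient of $w^m$ in the first equation of \eqref{evol}. The only term involving index $m$ is
\[\eta(\delta_i\phi_{(0)},\partial_a\phi_{(m)})=\sum_be_i^b\,\partial_a\phi^b_{(m)}=\hat e_i(\phi^a_{(m)}).\]
The other terms on the left have degree at most $(6l-1)+(6(m-l)-2)=6m-3$. Each term on the right has at most three factors, whose indices have sum at most $m-1$, and a factor of index $l$ lies in $\cP_{6l+1}$. So these terms also lie in $\cP_{6m-3}$, and hence $\phi_{(m)}\in\cP_{6m-2}$. In the same way \eqref{one} gives $\<\delta_i\phi_{(0)},\partial_a\theta_{(m)}\>\in\cP_{6m-1}$. These pairings determine $\partial_a\theta_{(m)}$, because its last $n-r$ components vanish. This proves \eqref{deg}.

\emph{Step 3: convergence.} Fix $z$, and write $y=y'+\sum v_i\hat e_i(t)$ with $y'$ in a fixed transversal. Put $p=(w,t,y')$, translated so that $x$ is the origin, and identify $v$ with $\sum v_ie_i(0)\in I_x$. The coefficients of $w^m$ in $\phi$ and $\theta$ are bounded by $C^{m+1}$ for small $v$. By \eqref{deg} and Cauchy's inequalities, for $m\geq1$ they are bounded by $C^{m+1}(1+|v|)^{6m}$ for all $v$. Thus $\phi$ and $\theta$ extend holomorphically to the domain $|p|<c(1+|v|)^{-6}$, where
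\[|\phi|\leq C,\qquad|\theta|\leq C(1+|v|),\qquad\theta(0,v)=x+v.\]
The identity $f(\theta)=w^{-k}\phi$ persists by analytic continuation.

The Jacobian of $(p,v)\mapsto\theta$ at $p=0$ is a nonzero polynomial in $v$. It is therefore bounded below for large $v$ in some open $\bC^*$-invariant cone. By the inverse function theorem with Cauchy estimates there is an $N$ such that, for such $v$, the map has a holomorphic inverse on the ball of radius $|v|^{-N}$ about $x+v$. On these balls $1/f_1=w^k$ and $f/f_1=\phi$ are holomorphic and uniformly bounded. Their compositions with $x+\zeta^Nu+\zeta^{-1}v$ therefore extend across an open subset of $\zeta=0$. So $f$ is tame, and so is $\psi=f-\Pi$.
\end{proof}

Note from Step 1 that $K_x$ is locally constant along $x+K_x$. Also $I_x$ contains $\eta(\nu)$ for the conormal vector $\nu$ at $x$, and lies in the span of such vectors at nearby points.

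\section{Periodic tame functions}\label{three}

This section does not involve the heavenly equation. Let $I\subset V$ be a complex subspace with $I+\bar I=V$, and write points of $V=I'\oplus I$ as $(u,v)$. Since $I+\bR^n=V$, the lattice acts cocompactly on $I'=V/I$. Call a meromorphic function \emph{rational along $I$} if it is a ratio of polynomials in $v$ whose coefficients are meromorphic in $u$.

\subsection{From one affine space to all its translates}

\begin{prop}\label{spread}
A periodic meromorphic function which is tame along $I$ is rational along $I$.
\end{prop}

\begin{proof}
We begin with an estimate for the means $S(v,R)$ of a plurisubharmonic function on $I=\bC^r$ over the sphere with centre $v$ and radius $R$. For each $\rho>0$ there is an $R_0$, independent of the function, such that
\begin{equation}\label{shift}
S(v,R)-S(v,R_0)\leq S(0,4R)-S(0,R_0)\qquad(|v|\leq\rho,\ R\geq R_0).
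\end{equation}
Indeed, $n(v,t)=t\,\partial_tS(v,t)$ is increasing in $t$, and is $t^{2-2r}$ times the normalised Riesz mass of the ball $B(v,t)$. Hence
\[\frac{n(v,t)}t\leq(1+\rho/t)^{2r-1}\,\frac{n(0,t+\rho)}{t+\rho}.\]
Choose $R_0\geq\rho$ with $\int_{R_0}^\infty\big((1+\rho/t)^{2r-1}-1\big)\,dt/t\leq\log2$. Then the left-hand side of \eqref{shift} is at most $S(0,2R)-S(0,R_0)+n(0,2R)\log2$, and the last term is at most $S(0,4R)-S(0,2R)$.

Now write the given function as $g=G_0/G_1$ using Lemma \ref{normal}. We may assume $I'\neq0$. Let $\Phi(u,R)$ be the mean of $\log|G(u,-)|$ over $|v|=R$, and put
\[m(a,b)=\sup_{|u|\leq e^a}\Phi(u,e^b).\]
This is a convex function on $\bR^2$, and $m(-Nb,b)\leq db+C$ for $b\geq0$. By convexity
\begin{equation}\label{gain}
m(a,b+t)\leq m(a+Nt,b)+dt\qquad(t\geq0).
\end{equation}
Fix $a_0$ so that the $\Lambda$-translates of the ball $|u|<e^{a_0}$ cover $I'$, and put $a_1=a_0+N\log8$. We claim that for large $b$
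\begin{equation}\label{loss}
m(a_1,b)\leq m(a_0,b+\log4)+C.
\end{equation}

Since $g$ is periodic, translation by $\lambda\in\Lambda$ changes $\log|G|$ by a pluriharmonic function. In particular the analytic set $Z=\{u:G(u,-)\equiv0\}$ is $\Lambda$-invariant. Each point of $I'$ is the centre of a disc whose boundary avoids $Z$. So by the maximum principle there is a compact set $\Sigma\subset I'\setminus Z$, independent of $b$, with $m(a_1,b)\leq\sup_\Sigma\Phi(-,e^b)$.

For $u\in\Sigma$ write $(u,0)=(u',v')+\lambda$, with $|u'|\leq e^{a_0}$ and $\lambda$ in a fixed finite subset of $\Lambda$. The mean of a pluriharmonic function is its value at the centre. So up to a bounded error, $\Phi(u,R)$ is the mean $S(v',R)$ for the function $\log|G(u',-)|$. The points $u'$ lie in a compact subset of $I'\setminus Z$, so $S(v',R_0)$ is bounded above and $S(0,R_0)$ is bounded below. Thus \eqref{shift} gives $\Phi(u,R)\leq\Phi(u',4R)+C$, which proves \eqref{loss}.

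Combining \eqref{gain} and \eqref{loss} gives $m(a_0,b+\log8)\leq m(a_0,b+\log4)+C$, and hence $m(a_0,b)=O(b)$. So for $u$ in an open set the Nevanlinna characteristic of $g(u,-)$ is at most $C\log R+O(1)$, and $g(u,-)$ is rational of degree at most $C$. Finally, the relation $P_1g=P_0$, for polynomials in $v$ of degree at most $C$, is a linear system with coefficients meromorphic in $u$. It has a nonzero solution for all $u$ in an open set, and therefore has a nonzero meromorphic solution.
\end{proof}

\subsection{Two lemmas on complex tori}

\begin{lemma}\label{tori}
Let $g$ be periodic and rational along $I$.
\begin{itemize}
\item[(a)] It is constant along $I\cap\bar I$.
\item[(b)] If it is holomorphic then it is constant.
\item[(c)] If $I\cap\bar I=0$ and the torus $A=V/(I+\Lambda)$ is not an abelian variety, then $\partial_\lambda g=0$ for a nonzero $\lambda\in\Lambda$ depending only on $I$.
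\end{itemize}
\end{lemma}

\begin{proof}
(a) If $e\in I$ is real, choose $t_j\to\infty$ with $t_je\to0$ in $\bT$. For general $\theta$ the rational function $h(t)=g(\theta+te)$ satisfies $h(t+t_j)\to h(t)$, and so is constant.

(b) Here $g$ is a polynomial in $v$ with holomorphic coefficients. By cocompactness it has polynomial growth on $V$, so it is a periodic polynomial.

(c) The kernel $B\subset A$ of the algebraic reduction is a nonzero subtorus which preserves every divisor on $A$ \cite[Chapter 2]{BL}. It corresponds to a rational subspace $V_B=I_B\oplus\bar I_B$ with $I_B\subset I$. Write $g=P_0/P_1$ with $P_0,P_1$ coprime polynomials in $v$, and $P_1$ monic for a graded monomial order. Translations preserve this normalisation, so each $P_i$ is periodic. Its poles are pulled back from $A$, so it is holomorphic on a general coset of $V_B$. By (b) it is constant on these cosets.
\end{proof}

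The second lemma is well known. We normalise a theta function $\vartheta$ so that $\|\vartheta\|=|\vartheta|e^{-q}$ is periodic for a Hermitian form $q$.

\begin{lemma}\label{zeros}
The theta function of an ample divisor on an abelian variety has infinitely many zeros on every complex affine line in the universal cover.
\end{lemma}

\begin{proof}
Otherwise Hadamard's theorem shows that on the line $\|\vartheta\|\leq\exp\big(\Re(as^2)-c|s|^2+O(|s|)\big)$ for large $s$. Hence $\|\vartheta\|\to0$ along some real ray starting at a point where $\vartheta\neq0$. This contradicts the recurrence of linear flows on a compact torus.
\end{proof}

\section{The polar divisor}\label{four}

In this section we fix a generic point $z\in U$ and drop it from the notation.

\subsection{Irreducible components}
For an irreducible component $D\subset\bT$ of $\cD$, let $S_D$ be the largest rational subspace whose translations preserve $D$, and put $V_D=S_D^\perp$.

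\begin{prop}\label{cyl}
The subspaces $K_D=K_x$ and $I_D=I_x$ do not depend on the good point $x\in D$. We have $V_D=I_D\oplus\bar I_D$, and $D$ is the inverse image of an ample divisor on the compact torus $V/(K_D+\Lambda)$. Moreover $\cD$ is not invariant under $V_D$.
\end{prop}

\begin{proof}
The good points form a connected manifold $D^\circ$, on which $S_D\subset K_x$. If $S$ is the smallest rational subspace containing $K_x\cap\bR^n$, then $x+S\subset D$, because $x+K_x\subset D$ and $D$ is a closed analytic subset of $\bT$. For each rational $S\not\subset S_D$ the condition $x+S\subset D$ defines a proper analytic subset of $D$. So the closed subset of $D^\circ$ on which $K_x\cap\bar K_x\neq S_D$ lies in a countable union of proper analytic subsets. Its complement $D^{\circ\circ}$ is therefore dense and connected. For $x\in D^{\circ\circ}$ we have $I_x+\bar I_x=V_D$.

Fix such an $x$. For each $\xi\in V$ with $x+V_D+\bC\xi\not\subset\cD$ there is a Laurent expansion
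\[\psi(x+\theta+s\xi)=\sum_mg_{m,\xi}(\theta)\,s^m,\qquad\theta\in V_D.\]
The $g_{m,\xi}$ are periodic meromorphic functions on $V_D$. They are tame along $I_x$, as one sees by expanding $\psi(x+\zeta^N(u+s\xi)+\zeta^{-1}v)$ in $s$. By Proposition \ref{spread} they are rational along $I_x$. By \eqref{full} no nonzero real vector in $V_D$ annihilates all of them. So Lemma \ref{tori} shows that $I_x\cap\bar I_x=0$, that the Hodge structure $V_D=I_x\oplus\bar I_x$ is polarisable, and that some $g_{m,\xi}$ has a pole. The last fact would be impossible if $\cD$ were pulled back from $V/V_D$.

By Baire's theorem a single integral skew form on $V_D$ polarises $I_x$ for a non-meagre set of $x$. Then $I_x$ is Lagrangian for this form throughout $D^\circ$. The associated Hermitian form on $I_x$ is non-degenerate on the connected set $D^{\circ\circ}$, and hence positive there. So $x\mapsto I_x$ is a bounded holomorphic map, taking values in the closure of the Siegel disc, and it extends to the normalisation $\tilde D$ of $D$. For $x\in D^{\circ\circ}$ the extension is constant on the lift of $x+K_x$. This affine space meets the compact torus, since $K_x+\bar K_x=V$. Each co-ordinate of the map therefore attains its maximum modulus on a compact subset of $\tilde D$, and so the map is constant.

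Since $K_D+\bar K_D=V$ and $K_D\cap\bar K_D$ is rational, $V/(K_D+\Lambda)$ is a compact torus. The divisor $D$ descends to it. The descended divisor has finite stabiliser because $K_D$ is the whole kernel of the Gauss map, and so it is ample.
\end{proof}

In particular every component meets the compact torus, so there are finitely many of them.

\subsection{The whole divisor}
Define
\[F=\sum_DI_D,\qquad V'=F+\bar F=\sum_DV_D,\qquad V''=(V')^\perp=\bigcap_DS_D.\]
The space $F$ is spanned by the vectors $\eta(\nu)$, where $\nu$ is conormal to $\cD$ at a good point. If there are no poles then $V''=V$.

\begin{prop}\label{whole}
The subspace $F$ is isotropic, $\cD$ is invariant under $F^\perp$, and $\psi$ is a polynomial of bounded degree along $F$. We have $V'=F\oplus\bar F$ and $V=V'\oplus V''$. The functions $\psi(-+\theta'')$ on $V'$, for $\theta''\in V''$, span a finite-dimensional space.
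\end{prop}

\begin{proof}
Let $\vartheta_D$ be a theta function for $D$, viewed as a $K_D$-invariant function on $V$. We first show that $I_D\subset K_{D'}$ for all components $D,D'$. We know this for $D=D'$. Otherwise take a good point $x\in D$, so that $\vartheta_{D'}(x)\neq0$, and apply Lemma \ref{normal} along $x+I_D$ to a component of $\psi$ with a pole on $D'$. Its denominator $G_1$ is divisible by $\vartheta_{D'}$. The part of $G_1$ of lowest degree in $u$ is a nonzero polynomial, and is divisible by $\vartheta_{D'}(x+v)$. So $\vartheta_{D'}$ has finitely many zeros on a general line in $x+I_D$, and Lemma \ref{zeros} gives the claim. Hence $F\subset\bigcap K_D=F^\perp$.

Next, $V'\not\subset K_D$ for every $D$. For otherwise $V'\subset S_D$, so $V_D\subset V''$, contrary to the last statement of Proposition \ref{cyl}. By Lemma \ref{zeros} every coset of $V'$ therefore meets every $D$.

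Let $\vartheta$ be a product of powers of the $\vartheta_D$ such that $\tilde\psi=\vartheta\psi$ is entire. The function $\vartheta$ and its factors of automorphy are $F^\perp$-invariant. In particular $\tilde\psi$ is tame along $x+I_D$ for each good $x\in D$. By Lemma \ref{normal} there are $N,d$ such that $\partial_e^j\tilde\psi$ vanishes at $x$ to order at least $(j-d)/N$, for all $j$ and all $e\in I_D$. This is an analytic condition on $x$, so by Baire's theorem one pair $(N,d)$ works on all of $D$. Choose a basis of $F$ whose vectors each lie in some $I_D$, and expand
\[\tilde\psi(\theta+v)=\sum_Ja_J(\theta)\,v^J,\qquad v\in F.\]
Derivatives along $F$ do not lower the order of vanishing along $D$. So each $a_J$ vanishes along some component to order at least $c|J|-C$.

Fix a coset of $V'$. Choose a ball $\Sigma$ in it which meets every $D$, and whose translates by $F+(\Lambda\cap V')$ cover the coset. Let $m(R)$ be the maximum of $|\tilde\psi(\theta+v)|$ for $\theta\in\Sigma$ and $\max|v_i|\leq R$. By the Schwarz lemma there is a larger ball $\Sigma'$ in the coset with $\sup_\Sigma|a_J|\leq C8^{-|J|}\sup_{\Sigma'}|a_J|$ for all $J$. By quasi-periodicity and Cauchy's inequalities, $\sup_{\Sigma'}|a_J|\leq CR^{-|J|}m(R+C)$. So for large $R$
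\[m(4R)\leq C\sum_J2^{-|J|}\,m(R+C)\leq C\,m(2R).\]
Thus $m$ has polynomial growth, and $\tilde\psi$ is a polynomial along $F$ on this coset. By Baire's theorem the degree is bounded independently of the coset.

Lemma \ref{tori}(a) and \eqref{full} now give $F\cap\bar F=0$. On each coset of $V'$ the periodic function $\|\vartheta\|\cdot|\psi|$ has polynomial growth, while $\|\vartheta\|$ is $V''$-invariant. So on a general coset of the rational subspace $V'\cap V''$ the function $\psi$ is a periodic polynomial, and hence constant. By \eqref{full} we get $V'\cap V''=0$. Finally, the functions $\tilde\psi(-+\theta'')$ on $V'$ are polynomials of bounded degree along $F$ with a common factor of automorphy. They are thus sections of a fixed holomorphic vector bundle on a compact torus, which gives the last statement.
\end{proof}

\section{Directions without poles}\label{five}

In this section we complete the proof of Theorem \ref{main}. The remaining step is

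\begin{prop}\label{liou}
For generic $z$ we have $V''=0$.
\end{prop}

We suppose that $V''\neq0$ for a non-meagre set of $z$, and reach a contradiction in Section \ref{contra}. The idea is to repeat the argument of Proposition \ref{key} at a point where $\psi$ is finite but very large.

\subsection{Separation of variables}
By Baire's theorem we may shrink $U$ so that, for a dense set of $z$, the subspaces $V'$ and $V''\neq0$, the degree bound and the dimension in Proposition \ref{whole} are the same. Good points move holomorphically with $z$. So after shrinking again there is a holomorphic family $F_z$ with $V'=F_z\oplus\bar F_z$, which agrees with the previous one on this dense set. By continuity $\cD$ is $V''$-invariant, $\psi$ is a polynomial of degree at most $d$ along $F_z$, and the determinants $\det\big(\psi_{j_a}(z,\theta'_a+\theta''_b)\big)_{a,b}$ of large size vanish identically.

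Choose points $\theta'_a,\theta''_b$ and indices $j_a$ giving a nonzero determinant of maximal size $k$, and shrink $U$ so that this matrix is holomorphic and invertible. Expanding the determinants of size $k+1$ gives
\[\psi(z,\theta'+\theta'')=\Xi(z,\theta')\,g(z,\theta''),\]
where $g\colon U\times V''\to\bC^k$ is holomorphic and periodic. The matrix $\Xi$ has columns $\psi(z,\theta'+\theta''_b)$, which for each $z$ are linearly independent functions of $\theta'$. After a further shrinking of $U$ we have
\begin{equation}\label{remez}
|b|\leq C\Big(\frac{1+|\theta'|}\delta\Big)^C\sup_{B(\theta',\delta)}|\Xi(z,-)\,b|\qquad(b\in\bC^k,\ \theta'\in V',\ 0<\delta<1).
\end{equation}
To see this, note that periodicity and polynomial extrapolation along $F_z$ reduce us to $\theta'$ in a compact set. There we clear denominators locally. By compactness the jets of the columns of some fixed order are linearly independent at every point, and Cauchy's inequalities give \eqref{remez}.

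Write $g=\sum_\beta g_\beta(z)e^{2\pi i\<\beta,\theta''\>}$. By fullness there is a finite set $\mathcal B$ spanning $(V'')^*$ such that $g_\beta\not\equiv0$ for $\beta\in\mathcal B$. We shrink $U$ so that $|g_\beta|\geq c$ for these $\beta$.

\subsection{Choice of a point}
Let $B(\rho)\subset U\times V'$ be the product of two closed balls of radius $\rho$ with fixed centres, chosen so that $\Xi$ is holomorphic near $B(2\rho_0)$. For a large parameter $R$ and $0\leq s\leq\rho_0$ put
\[\Omega_s=B(\rho_0+s)\times\{|\Im\theta''|\leq R+s\},\qquad\mu(s)=\max_{\Omega_s}|\psi|.\]
By \eqref{remez} we have $|g|\leq C\mu(s)$ on $\Omega_s$, so $\log\mu(0)\geq cR$. There is an $s\leq\rho_0/2$ such that, with $\mu=\mu(s)$ and $\ell=\log\mu$,
\[\mu(s+\ell^{-2})\leq2\mu.\]
This is Borel's lemma: otherwise iterating $s\mapsto s+(\log\mu(s))^{-2}$ from $s=0$ would make $\mu(s)$ unbounded on $[0,\rho_0/2]$. From now on constants are independent of $R$.

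Choose $P_0\in\Omega_s$, with $\Re\theta''$ bounded, and a unit vector $\xi\in V$ with $\<\psi(P_0),\xi\>=i\mu$. Put $\nu=\mu^{-1}d_\theta\<\psi,\xi\>(P_0)$. Since $|\<\psi,\xi\>|$ is stationary at $P_0$ in the real directions of $V''$, the covector $\nu|_{V''}$ is real. It has norm at least $c$. Indeed, up to sign it is a subgradient at $\Im\theta''(P_0)$ of the convex function
\[h\longmapsto\log\max\{|\psi|:(z,\theta')\in B(\rho_0+s),\ \Im\theta''=h\},\]
which equals $\ell\geq cR$ there, and is at most $C$ at $h=0$. The $V''$-component of $\eta(\nu)$ is therefore real, of norm at least $c$.

Put $\phi=f/\mu$ and $H=\partial_\theta\phi$. On the ball of radius $\ell^{-2}$ about $P_0$ we have $|\phi|\leq3$. Let $\Delta_j$ be the maximum of $\|\wedge^jH\|$ on the ball of radius $\ell^{-2}/4$, and put $L_j=\ell^{j/2n}$. Then $\Delta_1\geq c$. On the other hand \eqref{heaven} gives $H\eta H=O(\ell^2/\mu)$, so $\Delta_n<e^{-L_n}$. Hence there is an $r$ with $1\leq r<n$ such that, writing $L=L_r$ and $L'=L_{r+1}$,
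\[\Delta_r\geq e^{-L},\qquad\Delta_{r+1}<e^{-L'}.\]
Call a quantity \emph{moderate} if it is at most $e^{CL\log\ell}$, and \emph{negligible} if it is at most $e^{-L'/3}$. Note that powers of $\ell$ are moderate, that $L\log\ell=o(L')$, and that $L'\leq\ell^{1/2}$.

Let $\kappa\geq2$ be a constant, to be fixed in Section \ref{contra}, and put $T=\ell^{2\kappa+1}$. By the three circles theorem there is a point $P_1=(z_1,\theta_1)$ within distance $\ell^{-10}/T$ of $P_0$ at which $\|\wedge^rH\|^{-1}$ is moderate.

\subsection{Continuation along a long line}

\begin{lemma}\label{tube}
There is a vector $e=\eta(\nu)+O(\ell^{-6}/T)$, a circle $|v|=T_1$ with $cT\leq T_1\leq T$, and a number $\delta>0$ with $1/\delta$ moderate, such that $|\psi(z_1,-)|\leq\mu^2$ on the ball $B(\theta_1+ve,\delta)$ for every $v$ on the circle.
\end{lemma}

\begin{proof}
Make a unitary change of co-ordinates so that the symmetric matrix $H(P_1)$ is diagonal, with entries of decreasing modulus. Let $p$ be the first $r$ components of $\phi$, and $y$ the last $n-r$ components of $\theta-\theta_1$. By the inverse function theorem $(p,y,z)$ are co-ordinates on a polydisc about $(p_1,0,z_1)$ whose radius has moderate inverse. Since $\phi$ is closed there is a generating function $G(p,y,z)$ with
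\[\phi=(p,G_y),\qquad\theta-\theta_1=(-G_p,y).\]
The entries of $G_{yy}$ are $(r+1)$-minors of $H$ divided by its leading $r$-minor. So $G=G^0+G^1$, where $G^0$ is the Taylor polynomial of degree one in $y$, with moderate coefficients, and $e^{L'}G^1$ is moderate.

Let $\partial_a=\sum a_i\,\partial/\partial p_i$, with the constants $a_i=dp_i(\xi)(P_1)$. Put $Y=\eta(\partial_a\phi)$ and $e=Y(P_1)$. At $P_1$ the difference $H\xi-\partial_a\phi$ is negligible. The derivatives of $H$ are $O(\ell^4)$, so $e=\eta(\nu)+O(\ell^{-6}/T)$. Let $\hat Y$ and $\hat e$ denote the $y$-components. Equation \eqref{param} shows that
\[\eta(\partial_a\phi,\partial\phi/\partial p_i)(P_1)=e^i+G_{p_iy}(P_1)\cdot\hat e\]
is $\mu^{-1}$ times a moderate quantity. It follows that $1/|\hat e|$ is moderate, and that $e$ differs from $(-G_{py}(P_1)\hat e,\hat e)$ by $\mu^{-1}$ times a moderate quantity.

Write $y=v\hat e+y^\perp$, with $y^\perp$ orthogonal to $\hat e$. Equation \eqref{param} for the fields $\partial_a$ and $\partial_v$ now reads
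\begin{equation}\label{ck}
\partial_v^2G^1=(\hat e-\hat Y)\cdot\partial_y\partial_vG^1+\mu^{-1}P,
\end{equation}
where $P$ is a polynomial of degree at most three in the second derivatives of $G$, with moderate coefficients. The factor $\hat e-\hat Y$ is the sum of a moderate function of $(p,z)$ vanishing at $(p_1,z_1)$, and a term linear in $\partial_p\partial_yG^1$. Rescale by
\[v=Tv',\qquad y^\perp=\rho y',\qquad(p,z)=(p_1,z_1)+\rho^5(p',z'),\qquad G^1=e^{-L'/2}G',\]
where $1/\rho$ is moderate, but larger than a suitable power of $T$ and of the moderate quantities met so far. Then \eqref{ck} expresses $\partial_{v'}^2G'$ as a polynomial in the second derivatives of $G'$. Its coefficients are holomorphic on the unit polydisc and tend to zero uniformly as $R\to\infty$: the three kinds of term carry the factors $\rho^4T$, $e^{-L'/2}$ and $\mu^{-1}e^{L'/2}$ respectively. The Cauchy data of $G'$ on $v'=0$ also tend to zero. We solve for $\partial_{v'}^2G'$ by the implicit function theorem, and apply the Cauchy-Kovalevskaya theorem. It shows that $G'$ extends, with a uniform bound, to a polydisc of radius $c$ independent of $R$.

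Set $z=z_1$. The maps $\theta(p,y)$ and $\phi(p,y)$ extend to this polydisc with moderate bounds, and the identity $f(\theta)=\mu\phi$ persists. For $|v|\leq cT/2$ the point $\theta(p_1,v\hat e)$ differs negligibly from $\theta_1+ve$. Let $J(v)$ be the Jacobian of $(p,y)\mapsto\theta$ at $(p_1,v\hat e)$. Then $J$ is moderate on this disc, and $1/J(0)$ is moderate. By the minimum modulus theorem \cite[Chapter I]{Lev}, $1/J$ is moderate on some circle of radius comparable to $T$. The inverse function theorem at the points of this circle gives the result.
\end{proof}

\subsection{The contradiction}\label{contra}
Let $e''$ and $\theta_1''$ be the $V''$-components of $e$ and $\theta_1$. By Lemma \ref{tube} and \eqref{remez},
\begin{equation}\label{gbound}
|g(z_1,\theta''+ve'')|\leq\mu^3\qquad\text{for }|\theta''-\theta_1''|\leq1/\mu
\end{equation}
and $|v|=T_1$. Since $g$ is holomorphic this holds for all $|v|\leq T_1$. Recall that $|\Re e''|\geq c$ and $\Im e''=O(\ell^{-6}/T)$. Choose $\beta\in\mathcal B$ such that $\lambda=\<\beta,e''\>$ has $|\Re\lambda|\geq c$, and put
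\[g^*(\theta'')=\int_{-\ell^{2\kappa}}^{\ell^{2\kappa}}g(z_1,\theta''+ve'')\,\exp\big(-2\pi i\lambda v-v^2/\ell^{2\kappa}\big)\,dv.\]
This entire periodic function has three properties.
\begin{itemize}
\item[(i)] Its Fourier coefficient of index $\beta$ is $g_\beta(z_1)\int\exp(-v^2/\ell^{2\kappa})\,dv$, which has norm at least $c$.
\item[(ii)] It is bounded by $\mu^2$ on the tube $|\Im\theta''|\leq R+s+\ell^{-2}/2$.
\item[(iii)] It is bounded by $\mu^4\exp(-c\ell^\kappa)$ on the ball $B(\theta_1'',1/\mu)$.
\end{itemize}
For (iii), replace the interval by the other three sides of a rectangle of height $\ell^\kappa$, on the side where $e^{-2\pi i\lambda v}$ decays, and use \eqref{gbound}.

We propagate (iii) inside the tube by the three circles theorem. Passing to the ball of radius $\ell^{-2}/8$ multiplies the negative upper bound for $\log|g^*/\mu^2|$ by a factor at least $c/\ell$. A chain of $O(\log\ell)$ balls of geometrically increasing radius then leads to a real torus at distance one from the boundary, and boundedly many further balls cover this torus. Each of these steps costs a constant factor. So on this torus
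\[\log|g^*/\mu^2|\leq\ell^{-C_1}(2\ell-c\ell^\kappa),\]
where $C_1$ does not depend on $\kappa$. Take $\kappa=C_1+2$. Since $R\leq C\ell$, the Fourier coefficient in (i) is at most $\exp(C\ell-c\ell^2)$. This is a contradiction for large $R$, and proves Proposition \ref{liou}.\qed

\subsection{Proof of Theorem \ref{main}}\label{end}
For generic $z$, Propositions \ref{whole} and \ref{liou} show that $F_z$ is Lagrangian, that $V=F_z\oplus\bar F_z$, and that (b) holds. The vectors tangent to $\cD_z$ at every point are exactly those of $F_z^\perp=F_z$. So $\cD_z$ descends to a divisor on $A_z$ with finite stabiliser, which is therefore ample. This gives (a).

Now let $\cD\subset X/2\pi i\,\cL$ be the union of the polar components of the Hessian which are not pulled back from $M$. The fibrewise Chern class of $\O(\cD)$ is a flat integral skew form $E$ on $\cL$, and for generic $z$ it polarises $F_z$. It remains to extend $F$ holomorphically over $M$.

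Take a point of $M$ outside the proper analytic subset over which $\cD$ contains a whole fibre. Near it, cover the compact torus by finitely many charts in which $\cD$ is given by a Weierstrass polynomial $\tau$ in a fibre variable. For generic $z$ every component of $\cD_z$ meets the compact torus. So $e\in F_z$ precisely if the remainders of $\partial_e\tau$ modulo $\tau$ vanish at $z$. This is a linear system for $e$ with coefficients holomorphic in $z$. Hence $z\mapsto F_z$ extends holomorphically outside a proper analytic subset, with values in the closure of the Siegel disc of $E$. By Riemann's extension theorem it extends across both analytic subsets. By the maximum principle the extension takes values in the Siegel disc itself.\qed

\section{Spaces of stability conditions}\label{six}

We now combine Theorem \ref{main} with the distance-decreasing property of period maps.

\subsection{A bound on automorphisms}
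Suppose that $\cL$ is trivial, as it is on a space of stability conditions. An automorphism of a Joyce structure is an automorphism $\Phi$ of $M$ preserving $\cL$ and $\eta$, whose derivative $\Phi_*$, possibly followed by a translation in the fibres, preserves the Hessian of $W$. Let $d_M$ be the Kobayashi pseudo-distance, normalised so that the upper half-plane has curvature $-1$.

\begin{cor}\label{schwarz}
If $\Phi$ is an automorphism of a full meromorphic Joyce structure, then
\[2\log\|\Phi_*\|\leq d_M(\sigma,\Phi(\sigma))\]
for every $\sigma\in M$, where the norm is taken in the Hodge metric at $\sigma$.
\end{cor}

\begin{proof}
The data $(F,E)$ are determined by the polar divisor, so the period map from $M$ to Siegel space is $\Phi$-equivariant. It decreases Kobayashi distances. For a real symplectic matrix $g$, the Kobayashi distance from $F_\sigma$ to $gF_\sigma$ in Siegel space is $2\log\|g\|$, by the Cartan decomposition.
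\end{proof}

\subsection{Compact Calabi-Yau threefolds}

\begin{proof}[Proof of Theorem \ref{cy}]
We identify $\Gamma_\bQ=K_{\rm num}(Y)_\bQ$ with $\bQ\oplus N^1(Y)_\bQ\oplus N_1(Y)_\bQ\oplus\bQ$ by the Chern character, and with its dual by the Euler form. Let $\Phi=-\otimes L$. Since $L^3\neq0$ we have $\|\Phi_*^m\|\geq cm^3$. On the other hand $d_M(\sigma_t,\sigma_{t+m})\leq2\log m+C$, by comparison with a half-plane. By Corollary \ref{schwarz} an invariant Joyce structure is not full.

The rational vectors annihilating its curvature therefore form a nonzero subspace $N\subset\Gamma_\bQ$. It is preserved by $\Pic(Y)$, and hence by multiplication by divisor classes. By the hard Lefschetz theorem $N_1(Y)_\bQ=L\cdot N^1(Y)_\bQ$, so $N$ contains the class of a point. This class corresponds to $\pm\rk$ under the Euler form. If $N$ is also preserved by the twist in $\O_Y$, then it contains $[\O_Y]$, and so the classes of all line bundles. These span $\Gamma_\bQ$, so the curvature vanishes.

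For a quintic with hyperplane class $H$, Li \cite[Theorem 1.3]{Li} constructs a continuous family of stability conditions $\sigma^{a,b}_{\alpha,\beta,H}$, defined in particular for $\alpha>1/2$, $\beta\in\bR$, $b=0$ and $a=3\alpha^2/2$. Tensoring with $\O_Y(1)$ increases $\beta$ by one. After multiplying the imaginary part by $\sqrt3\alpha$, the central charge is $-\int e^{-tH}\operatorname{ch}$ with $t=\beta+i\sqrt3\alpha$. This is holomorphic in $t$, and gives the required family. Since $\O_Y(1)$ generates $\Pic(Y)$, the component containing it is preserved by $\Pic(Y)$.
\end{proof}

\subsection{Quivers with potential}
We recall the facts about tilting that we need; see \cite{KY} and \cite[Section 7]{BS}. Hearts obtained from the standard one by simple tilts have finite length. Their simple objects are spherical, and their quivers are the mutations of $Q$. Any central charge taking the simples to the upper half-plane defines a stability condition.

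Suppose that the charge of a single simple $S$ leaves the upper half-plane across the positive real axis. Then the stability condition continues into a tilted heart, in which $S$ is replaced by $S[1]$, and each other simple $S'$ by an object of class $[S']+\dim\Ext^1(S',S)\,[S]$. For the negative real axis the same holds with $S[-1]$ and $\Ext^1(S,S')$. The two tilted hearts, with their labelled simples, differ by the spherical twist in $S$. The group generated by the twists in the simples is unchanged by tilting, and preserves $M$.

\begin{proof}[Proof of Theorem \ref{quiver}]
\emph{Step 1: restriction to a leaf.} Let $\Gamma_0$ be the kernel of the Euler form on $\Gamma=K_0(\cC)$. A \emph{leaf} is a connected component $M_0\subset M$ of a locus where $Z|_{\Gamma_0}$ is fixed. If we also fix $\theta|_{\Gamma_0}$, and both values are generic, then $W$ restricts to a solution of (W1)--(W3) on $M_0$, for the non-degenerate form on $\Gamma/\Gamma_0$.

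This solution is full. Indeed, the rational vectors in $(\Gamma/\Gamma_0)^*_\bQ$ which annihilate the restricted curvature identically on $X$ form a proper subspace preserved by the twists. These act by transvections, and irreducibly because $Q$ is connected. So the subspace is zero, and a generic restriction is annihilated by none of the countably many nonzero lattice vectors. The twists act trivially on $\Gamma_0$, so Corollary \ref{schwarz} applies to any product of twists which preserves $M_0$.

\emph{Step 2: two families.} Suppose that some heart $\cA_0$ obtained by tilting has simples $S_1,S_2$ with $\Ext^1(S_1,S_2)=\bC^m$, where $m=2\cosh a\geq3$ and $a>0$. Define classes $\gamma_k$ for $k\in\bZ$ by
\[\gamma_0=-[S_1],\qquad\gamma_1=[S_2],\qquad\gamma_{k-1}+\gamma_{k+1}=m\gamma_k,\]
and let $\Gamma_1$ be their span. Let $Z_w$ be the central charge which vanishes on $\Gamma_1^\perp$ and satisfies
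\[Z_w(\gamma_k)=i\sinh(ka-w).\]
Let $Z_\infty$ be a generic central charge which vanishes on $\Gamma_1$ and takes the other simples to the upper half-plane. Consider the slit strip
\[\Omega=\{|\Im w|<\pi/2\}\setminus\{\Re w\in a\bZ,\ \Im w\leq0\},\]
and the point $w_0=a/2-i\pi/4$. Let $\Omega'\ni w_0$ be a relatively compact subdomain of $\Omega$, and $\Delta$ a disc centred at $0$. For small $\epsilon>0$ we construct holomorphic families
\[\sigma(w)\text{ with charge }Z_\infty+\epsilon Z_w\quad(w\in\Omega'),\qquad\sigma'(s)\text{ with charge }Z_\infty+\epsilon e^sZ_{w_0}\quad(s\in\Delta),\]
such that $\sigma(w_0)=\sigma'(0)$ has heart $\cA_0$. Each involves finitely many tilts, all at the vertices $1$ and $2$. The classes of the other simples change only by elements of $\Gamma_1$, so for small $\epsilon$ their charges stay in the upper half-plane.

For the first family, $Z_w(-\gamma_k)$ and $Z_w(\gamma_{k+1})$ lie in the upper half-plane when $ka<\Re w<(k+1)a$. When $w\in\Omega$ crosses the right edge of this region, $Z_w(\gamma_{k+1})$ crosses the positive real axis. At the left edge $Z_w(-\gamma_k)$ crosses the negative real axis. By induction the successive tilts give hearts $\cA_k$ whose simples at the two vertices have classes $-\gamma_k$ and $\gamma_{k+1}$, with an $m$-dimensional $\Ext^1$ from the first to the second. We use $\cA_k$ on the $k$th region.

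For the second family, $Z_{w_0}(S_1)$ has smaller phase than $Z_{w_0}(S_2)$. As $\Im s$ decreases we therefore tilt successively at $S_1,S_2,S_1[1],S_2[1],\dots$. At each step the other of the two simples is unchanged, because $\Ext^1(S_2,S_1)=0=\Hom(S_1,S_2)$. The same holds in reverse order as $\Im s$ increases.

Both families lie in one leaf $M_0$, since $\Gamma_0\subset\Gamma_1^\perp$. This leaf is generic, since $\Gamma_0\cap\Gamma_1=0$.

\emph{Step 3: comparison of distances.} Let $N$ be a positive integer, and suppose that $w_0-2Na\in\Omega'$ and $-N\pi i\in\Delta$. The hearts of $\sigma(w_0-2Na)$ and $\sigma'(-N\pi i)$ are both obtained from $\cA_0$ by $2N$ tilts at the vertices $1,2,1,2,\dots$. So the first is carried to the second, with its labelled simples, by a product $\Phi$ of twists in objects with classes in $\Gamma_1$. This $\Phi$ acts trivially on $\Gamma_1^\perp$, and sends $\gamma_k$ to $(-1)^N\gamma_{k+2N}$. Comparing central charges gives
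\[\Phi\big(\sigma(w_0-2Na)\big)=\sigma'(-N\pi i).\]
In particular $\Phi$ preserves $M_0$. Its spectral radius is $e^{2Na}$, so Corollary \ref{schwarz} gives
\begin{equation}\label{last}
4Na\leq d_{\Omega'}(w_0-2Na,w_0)+d_\Delta(0,-N\pi i).
\end{equation}

The Poincar\'e metric of the strip $0<\Im w<\pi/2$ has density $2$ on the line $\Im w=\pi/4$. The domain $\Omega$ strictly contains this strip and is invariant under translation by $a$. Its own density on that line is therefore at most $2-c$. Hence $d_\Omega(w_0-2Na,w_0)\leq(2-c)\,2Na+C$, which is less than $4Na-2$ for large $N$. Fix such an $N$. Choose $\Omega'$ so large that the first term in \eqref{last} is less than $4Na-1$, and $\Delta$ so large that the second is less than $1$, and only then choose $\epsilon$. This contradicts \eqref{last}.

So all arrow multiplicities in the mutation class of $Q$ are at most two, and the class is finite.
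\end{proof}

\end{document}
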